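\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{open}[theorem]{Open question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Ord}{\mathcal O}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\card}{card}

\begin{document}

\title{Difference matrices and generalised Rudin--Shapiro sequences\\ over every finite group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Generalised Rudin--Shapiro sequences are built from square difference matrices, also called generalised Hadamard matrices. It has been conjectured that such matrices exist only over groups of prime power order. We prove that they exist over every finite group, including the non-solvable ones. Consequently, every finite group carries a generalised Rudin--Shapiro sequence, whose correlations of order $2$ converge with a logarithmic error term. The proof rests on a gluing theorem, which turns separate solutions of an orthogonality problem at the characters of an abelian group into one common solution.

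\medskip\noindent
\emph{Keywords:} difference matrices, generalised Hadamard matrices, Rudin--Shapiro sequences, discrete correlations, orthogonal designs
\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

The Rudin--Shapiro sequence is produced by a finite automaton, and yet its pair correlations are those of a fair coin. Grant, Shallit and Stoll~\cite{GSS} and Tahay~\cite{Ta} looked for similar sequences on larger alphabets. Marcovici, Stoll and Tahay~\cite{MST} then showed that any square \emph{difference matrix} over an abelian group $G$ gives such a sequence on $G$. Their error term on the first $M$ terms is $O(\log M/M)$, whereas Tahay's product construction gives $M^{-1/d}$ when $|G|$ has $d\ge2$ prime factors.

This leaves the question of which groups have a square difference matrix. The question goes back to the work of Butson~\cite{Bu}, Drake~\cite{Dr} and Jungnickel~\cite{Ju}. To our knowledge all published examples are over $p$-groups, and a well-known conjecture, recorded for instance in~\cite{Hi,Ki}, asserts that there are no others. We prove that there is no restriction at all: \emph{every finite group has a square difference matrix}. The construction does not use the subgroups of $G$, so simple groups are treated like any others.

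Several ingredients come from earlier work. Section~\ref{sec:prime} combines the method of Seberry~\cite{Se} and Craigen~\cite{Cr} for Hadamard matrices with the idea of de Launey and Dawson~\cite{dLD} of simulating signs by Gauss sums. For a similar use of short sums of Golay lengths in the real case, see~\cite{AH}. The sets of Section~\ref{sec:good} were suggested by Boolean functions of low revealment~\cite{BSW}. Section~\ref{sec:general} uses Dillon's partial spread functions~\cite{Di}, a block structure in the spirit of Kharaghani~\cite{Kh} and of Davis and Jedwab~\cite{DJ}, and a graph decomposition theorem from~\cite{BKLO}. The main new steps are the gluing theorem (Sections~\ref{sec:good} and~\ref{sec:glue}) and the passage to non-commuting entries (Section~\ref{sec:general}).

\section{Definitions and presentation of the results}

We write $[n]=\{1,\dots,n\}$. The identity matrix is $I$ and the all-one matrix is $J$. A matrix is \emph{scaled unitary} if it is a positive multiple of a unitary matrix.

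\subsection{Difference matrices}

\begin{definition}
Let $G$ be a finite group. A \emph{difference matrix of size $k$} over $G$ is a $k\times k$ matrix $D$ with entries in $G$ such that, for $i\ne j$, the $k$ quotients $D(i,h)D(j,h)^{-1}$ take all values in $G$ equally often. We denote by $\Ord(G)$ the set of sizes that occur.
\end{definition}

The letter $U$ always denotes a finite abelian group, written additively. Two vectors $z,z'\in U^X$ are \emph{orthogonal at} a character $\chi$ if $\sum_x\chi(z(x)-z'(x))=0$. A square matrix over $U$ is a difference matrix exactly when its rows are pairwise orthogonal at every non-trivial character. This property is preserved by transposition, and by subtracting one row from all rows. We write $z\oplus z'$ for the vector $(x,x')\mapsto z(x)+z'(x')$, and similarly for matrices. Inner products multiply under $\oplus$, so $\Ord(U)$ is closed under products.

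A positive integer $m$ is \emph{admissible} for $U$ if it is even and divisible by every prime factor of $|U|$. Once $m$ is fixed, an integer is called \emph{smooth} if it divides a power of $m$.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Every finite group $G$ has a difference matrix of size larger than $1$. More precisely, there is an integer $u\ge2$ such that $u^{2d}\in\Ord(G)$ for all large $d$.
\end{theorem}

For abelian groups, the proof gives more information on the sizes.

\begin{theorem}\label{thm:ab}
Let $m$ be admissible for $U$, and let $n\ge1$. Then $nm^e\in\Ord(U)$ for all large $e$.
\end{theorem}

Index a difference matrix $D$ over $G$ by the digits $0,\dots,k-1$, and multiply it on the right by a constant so that $D(0,0)=1$. For $n=\sum_ix_ik^i$ written in base $k$, put
$$a_n=D(x_0,x_1)\,D(x_1,x_2)\,D(x_2,x_3)\cdots .$$
This sequence is $k$-automatic. For abelian $G$ it is the generalised Rudin--Shapiro sequence of~\cite{MST}. The results of that paper therefore apply on alphabets of every size. Their fibre argument also works without commutativity.

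\begin{corollary}
Every finite group $G$ carries a sequence $(a_n)$ as above, and for all $g\in G$ and $r,M\ge1$,
$$\Big|\card\{n<M: a_{n+r}a_n^{-1}=g\}-\frac M{|G|}\Big|\le r\,k^2\,\big(1+\log_k(M+r)\big).$$
\end{corollary}

\begin{proof}
Let $c$ be the highest position where the digits $x_i$ of $n$ and $y_i$ of $n+r$ differ. The fibre of $n$ is obtained by varying the digit $h$ in position $c+1$. On a fibre, $a_{n+r}a_n^{-1}=g_1D(y_c,h)D(x_c,h)^{-1}g_2$ with $g_1,g_2$ fixed, so all values occur equally often. For a given $c$, the fibres that meet both $[0,M)$ and its complement lie in a single interval of length $k^{c+2}$. Their elements satisfy $(n\bmod k^c)\ge k^c-r$, so they number at most $rk^2$. Finally $c\le\log_k(M+r)$.
\end{proof}

\subsection{The gluing theorem}

\begin{definition}
Let $\theta\in U^{L\times L}$, and let $\theta'$ be a matrix over $U$ with rows and columns indexed by $[L]\times[y]$. We say that $\theta'$ \emph{refines $\theta$ at $\chi$} if, for all square complex matrices $T_{ic}$ of a common size,
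$$\big(\chi(\theta_{ic})\,T_{ic}\big)\text{ is scaled unitary}\quad\Longrightarrow\quad\big(\chi(\theta'_{(i,a),(c,a')})\,T_{ic}\big)\text{ is scaled unitary.}$$
\end{definition}

Refinement is transitive. If $H$ is a square matrix whose rows are orthogonal at $\chi$, then $\theta\oplus H$ refines $\theta$ at $\chi$.

\begin{theorem}\label{thm:glue}
Let $m$ be admissible for $U$. For each non-trivial character $\chi$, let $\theta^\chi\in U^{L\times L}$ be a matrix depending only on $\ker\chi$. Then, for every large power $y$ of $m$, there is a single matrix of size $Ly$ that refines $\theta^\chi$ at $\chi$ for all $\chi\neq1$.
\end{theorem}

\section{Groups of prime order}\label{sec:prime}

\subsection{Templates}

Commuting normal matrices $A_1,\dots,A_K$ are \emph{complementary} if $\sum_vA_vA_v^*$ is a positive scalar matrix. Given such matrices, let $\Pi$ be the cyclic shift on $\Z_{8K}$, and for $v\in[K]$ put
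$$B_v=(\Pi^{2v-1}+\Pi^{1-2v})\otimes A_v,\qquad B_{K+v}=\Pi^{4K}(\Pi^{2v-1}-\Pi^{1-2v})\otimes A_v .$$
These $2K$ matrices are again complementary. The shifts they use form symmetric pairs that partition the odd residues. Define $D_0=0$ and
$$D_j=\begin{pmatrix}D_{j-1}&I\otimes B_j\\ I\otimes B_j^*&-D_{j-1}\end{pmatrix}.$$
By induction $D_j$ is Hermitian and $D_j^2=I\otimes\sum_{i\le j}B_iB_i^*$.

The blocks of $D_{2K}$ are indexed by $[4^K]\times\Z_{8K}$, and $D_{2K}$ exchanges even and odd residues. Keeping the even rows and the odd columns gives a scaled unitary matrix $D$. Each block column of $D$ has $4K$ occupied blocks. Each block row has exactly one occupied block for each odd residue, of the form $\pm A_v$ or $\pm A_v^*$.

Recording these symbols without their signs gives an array with $4^{K+1}K$ rows and $4K$ columns. When $4^{K+1}K$ divides $L$, the \emph{template} $T_{K,L}=(T_{ic})$ is the $L\times L$ array obtained by repeating all rows equally often and all columns equally often. Each row contains all indices $v$ equally often. A matrix $\theta\in U^{L\times L}$ \emph{solves} the template at $\chi$ if $(\chi(\theta_{ic})T_{ic})$ is scaled unitary for all complementary $A_1,\dots,A_K$.

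\begin{lemma}\label{lem:template}
Let $p$ be a prime and $q\ge p^{16K}$ a power of $p$. Let $h\in\Ord(\Z_p)$ be divisible by $4^K$, and put $L=4Kqh$. Then some matrix over $\Z_p$ solves $T_{K,L}$ at every non-trivial character.
\end{lemma}

\begin{proof}
Let $\varepsilon_{ic}$ be the signs of the occupied blocks of $D$. We first replace each sign by $\chi(F_{ic})$, for a $q\times q$ matrix $F_{ic}$ over $\Z_p$, keeping the whole matrix scaled unitary. For $p=2$, use $\varepsilon_{ic}$ times a fixed Hadamard matrix.

For odd $p$, let $\eta$ be the quadratic character of $\F_q$, and choose distinct $a_i\in\F_q$ for the block rows. Put $w=4K$. By Weil's bound \cite[Theorem 5.41]{LN}, any signs can be prescribed for $w$ of the values $\eta(a_i-b)$, since $q>(w2^w)^2$. So there are $b_c$ with $\eta(a_i-b_c)=\varepsilon_{ic}$ for all occupied blocks. Put
$$F_{ic}(x,x')=\tr\frac{(x-x')^2}{a_i-b_c}.$$
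Then $\chi(F_{ic})$ is a convolution matrix on $\F_q$. Its eigenvalues are $\mathfrak g\,\varepsilon_{ic}\,\chi(\tr((b_c-a_i)\xi^2/4))$ for $\xi\in\F_q$, where $\mathfrak g$ is a fixed Gauss sum. Hence $\chi(F_{ic})=\mathfrak g\,\varepsilon_{ic}P_iP'_c$ with $P_i,P_c'$ unitary, as required.

Now take $h/4^K$ diagonal copies of the result, so that the index in $[4^K]$ becomes an index in $[h]$. In each block row, once the other column indices are fixed, exactly one value of this index is occupied. Multiply on the right by $\chi(H)$ acting on this index, where $H$ is a difference matrix of size $h$. Every block is then a $p$th root of unity times the symbol prescribed by $T_{K,L}$.
\end{proof}

\subsection{Sizes}

\begin{proposition}\label{prop:prime}
Theorem~\ref{thm:ab} holds for $U=\Z_p$.
\end{proposition}

\begin{proof}
Write $\Ord=\Ord(\Z_p)$. We have $p,2p\in\Ord$ by~\cite{Bu}. Put $c_K=4p^{16K}(2p)^{2K}$. Lemma~\ref{lem:template} with all $A_v=1$ gives $c_n,nc_n\in\Ord$ for every $n$. If $m$ is a power of $p$, then $p=2$ and we are done. Otherwise $n_0=p$ and $n_1=mc_m$ are smooth, multiplicatively independent elements of $\Ord$.

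Call $K$ words $w_v$ of length $\nu$ over $\Z_p$ complementary if, for each $\chi\ne1$, the polynomials $P_v(\zeta)=\sum_j\chi(w_v(j))\zeta^j$ have $\sum_v|P_v|^2$ constant on the unit circle. Their circulant matrices are then complementary, so $\nu Kc_K\in\Ord$. We use three standard operations.
\begin{itemize}
\item If $H$ is a difference matrix of size $K$, the polynomials $\sum_j\chi(H_{vj})\zeta^{(j-1)\nu}P_j$ give $K$ complementary words of length $K\nu$.
\item The products $P_v(\zeta)P'_{v'}(\zeta^\nu)$ multiply the lengths and the numbers of words. So there are $n_0n_1$ complementary words of each length $n_0^an_1^b$.
\item Given $r$ families $P^{(1)},\dots,P^{(r)}$ of $n_0n_1$ words, take a difference matrix $H$ of size $p^j\in[r,pr)$. The concatenations $\sum_{i\le r}\chi(H_{li})\zeta^{o_i}P_v^{(i)}$, with the appropriate offsets $o_i$, are $n_0n_1p^j$ complementary words.
\end{itemize}
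The ratio of consecutive integers of the form $n_0^an_1^b$ tends to $1$. The greedy algorithm therefore writes $\nu$ as a sum of $o(\log\nu)$ of them. Thus $\nu$ has a multiple in $\Ord$ whose cofactor $Kc_K$ is smooth and of size $\nu^{o(1)}$.

Apply this to high powers of each prime factor of $m$. The exponent vectors of the resulting elements of $\Ord$ have directions arbitrarily close to the coordinate axes. Any positive integer vector is a positive rational combination of such vectors. Hence every $m'$ with the same prime factors as $m$ has a power in $\Ord$.

Take $m'=m^{f}/c_n$ with $f$ large, and let $m'^a\in\Ord$. Then $m^{af}=m'^ac_n^a$ and $nm^{af}=m'^ac_n^{a-1}(nc_n)$ belong to $\Ord$. For $n=m$ this gives two consecutive powers of $m$, hence all large powers. The case of general $n$ follows.
\end{proof}

\section{Good sets of frequencies}\label{sec:good}

We fix $U$, an admissible $m$, and a proper subgroup $N<U$ of prime order $p$, identified with $\F_p$. A non-trivial character of $U$ is \emph{lower} if it is trivial on $N$, and \emph{upper} otherwise. We shall construct families of vectors that lie in mutually orthogonal subspaces at the upper characters, although each family is evenly spread over the whole space at the lower characters.

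\subsection{Bases and covariances}

Let $\Gamma$ be a finite $\F_p$-vector space with a non-degenerate symmetric form $\langle\cdot,\cdot\rangle$, with values in $N$. For $\Omega\subset\Gamma$ and an upper $\chi$, let $V_\Omega^\chi\subset\C^\Gamma$ be the span of the functions $\chi(\langle\xi,\cdot\rangle)$, $\xi\in\Omega$. A \emph{basis of $\Omega$} is a list of $|\Omega|$ vectors of $U^\Gamma$ that each upper $\chi$ maps to an orthogonal basis of $V^\chi_\Omega$. The vectors $\langle\xi,\cdot\rangle$ form the \emph{standard} basis. For a subspace $H$ with $\Omega+H=\Omega$, we have the following rule:
\begin{equation}\label{eq:twist}
\text{adding a function $r:\Gamma/H^\perp\to U$ to all vectors of a basis of $\Omega$ gives a basis of $\Omega$.}
\end{equation}
Indeed, $\chi(r)$ has its frequencies in $H$, so multiplication by it is a unitary map preserving $V_\Omega^\chi$.

We say that $\Omega$ \emph{realises} a matrix $C$ if there is a random basis of $\Omega$ such that a uniformly chosen vector $z$ of this basis satisfies
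$$\E\,\chi(z(x)-z(x'))=C(x,x')\qquad\text{for all lower $\chi$ and all }x,x'\in\Gamma .$$
The realised matrices form a convex set. It contains $J$, by the standard basis. A product of sets realises tensor products. A disjoint union realises averages weighted by the cardinalities.

Put $R_\lambda=(1-\lambda)I+\lambda J$. We shall use the following \emph{box principle}. When $(\lambda_1,\dots,\lambda_T)$ ranges over an open box, each product $R_{\lambda_1}\otimes\dots\otimes R_{\lambda_T}$ is interior to the convex hull of these products, inside their affine span. To see this, perturb the $\lambda_j$ with $j\in S$ by $\pm\epsilon$, and average over the signs that have a prescribed product. This isolates the term of the expansion indexed by $S$, with either sign. The affine span contains $I$ and $J$, hence every $R_\lambda$ on the product space.

\begin{definition}
A set $\Omega$ is \emph{good} if it contains an affine line in every direction and realises $R_\lambda$ for some $\lambda<0$.
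\end{definition}

Disjoint unions of good sets are good. So are products, by the box principle.

On a set of $n$ points, with $n=a|U|+b$ and $0\le b<|U|$, define a random \emph{nearly balanced} function as follows. Take each element of $U$ exactly $a$ times, add $b$ independent uniform elements, and permute these values at random. At every non-trivial character, the correlation between two distinct points is
\begin{equation}\label{eq:bal}
\frac{b-n}{n(n-1)} .
\end{equation}
By~\eqref{eq:twist} with $H=\Gamma$, the whole space $\Gamma$ is good as soon as $|\Gamma|\ge|U|$.

\begin{lemma}\label{lem:lines}
If $\Omega$ contains a line in every direction, it realises $R_\alpha$ for some $\alpha\in[0,1)$. If $\Omega$ is good, it realises $I$ by a random basis whose probabilities lie in $\Z[1/m]$.
\end{lemma}

\begin{proof}
For each one-dimensional subspace $H$, choose a line of direction $H$ in $\Omega$. Modify the standard basis on this line by~\eqref{eq:twist}, with $r$ uniform. This realises a matrix $C_H$ whose entries are $1$ if $x-x'\in H^\perp$, and $1-p/|\Omega|$ otherwise. Therefore
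\begin{equation}\label{eq:signed}
\sum_H(J-C_H)=\frac{|\Gamma|}{|\Omega|}(J-I),
\end{equation}
and averaging over $H$ proves the first claim.

Realising $I$ means that $z(x)-z(x')$ is uniform modulo $N$ for $x\ne x'$. This is a rational linear system in the probabilities. If $\Omega$ is good, we get a solution by mixing $J$, the average of the $C_H$, and some $R_\lambda$ with $\lambda<0$, all with positive weights. Restrict the system to the support of this solution. By~\eqref{eq:signed} it also has a signed solution in $\Z[1/m]$. Solutions in $\Z[1/m]$ are then dense among the real solutions, so one of them is positive.
\end{proof}

\subsection{A partition into good sets}

\begin{proposition}\label{prop:good}
Some space $\Gamma$ has a partition into $p$ good sets of equal size.
\end{proposition}

\begin{proof}
\emph{Step 1: a good set that avoids $0$.} Let $q>p^2|U|$ be a power of $p$. Let $Y\subset\F_q$ be the kernel of the trace, and let $\tr y_0=1$. Equip $\Gamma_0=\F_q\times Y$ with the orthogonal sum of the trace form and any non-degenerate symmetric form on $Y$. The set $B_0=\F_q^*\times Y$ contains lines in all directions. It is partitioned by the affine subspaces
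$$\{((y+y_0)/a,\,y):y\in Y\},\qquad a\in\F_q^* .$$
If $H_a$ is the direction of such a subspace, then $(x,0)\in H_a^\perp$ exactly when $x\in\F_p\,a$.

Apply~\eqref{eq:twist} on each of these subspaces, with a nearly balanced function on the $n=q/p$ cosets of $H_a^\perp$. Two distinct points with the same $Y$-coordinate then have correlation
$$\frac{p-1}{q-1}+\frac{q-p}{q-1}\cdot\frac{b-n}{n(n-1)}=\frac1{q-1}\Big(\frac{p^2b}q-1\Big)<0 .$$
Adding a uniform function of the $Y$-coordinate, we realise $R_\lambda\otimes I$ with $\lambda<0$. Adding instead a nearly balanced function of the $Y$-coordinate to the standard basis, we realise $J\otimes R_{\lambda'}$ with $\lambda'<0$. The segment joining these two matrices contains some $R_\mu$ with $\mu<0$. So $B_0$ is good.

\emph{Step 2: a good set with a good complement.} Put $\Gamma_1=\Gamma_0^p$, $B=B_0^p$ and $A=\Gamma_1\setminus B$. For each direction $(\eta_i)_{i\in\F_p}$, the set $A$ contains the line $\{((t-i)\eta_i)_i:t\in\F_p\}$. So $A$ realises $R_\lambda$ for $\lambda\in[\alpha,1]$, with $0\le\alpha<1$. Both $B$ and $\Gamma_1$ realise $R_\lambda$ for $\lambda\in[-2\epsilon,1]$, with $\epsilon>0$.

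The set $B^T$ is good. We claim that its complement $\Omega$ in $\Gamma_1^T$ is good for large $T$. It contains $A\times\Gamma_1^{T-1}$, hence lines in all directions.

Let $\mathcal K_j$ be the convex hull of the products $\bigotimes_iR_{\lambda_i}$ with $\lambda_j\in[\alpha,1]$ and all $\lambda_i\in[-2\epsilon,1]$. Let $\mathcal K$ be the convex hull of all the $\mathcal K_j$. The set $\Omega$ is the disjoint union of the sets $B^{j-1}\times A\times\Gamma_1^{T-j}$, and the $j$th of them realises all of $\mathcal K_j$. Averaging over cyclic shifts of this partition, $\Omega$ realises all of $\frac1T(\mathcal K_1+\dots+\mathcal K_T)$. This includes every cyclically invariant element of $\mathcal K$. It is thus enough to show that $I$ is interior to $\mathcal K$.

Fix $\lambda_0\in(\alpha,1)$ and put $R=R_{\lambda_0}$, $P=R_{-\epsilon}$. On $\Gamma_1$ we have
$$I=\delta R+(1-\delta)P=\delta'J+(1-\delta')P,\qquad\text{with }0<\delta'<\delta<1.$$
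The first identity gives
$$I^{\otimes T}=(1-\delta)^TP^{\otimes T}+\sum_{j=1}^T\delta(1-\delta)^{j-1}\,P^{\otimes(j-1)}\otimes R\otimes I^{\otimes(T-j)} .$$
All the products in the sum over $j$ lie in $\mathcal K$. Expand the term $j=1$ with the second identity. One of the resulting terms is $\delta(1-\delta')^{T-1}R\otimes P^{\otimes(T-1)}$. Merging it with $(1-\delta)^TP^{\otimes T}$ gives a positive multiple of $R_\lambda\otimes P^{\otimes(T-1)}$, where $\lambda\to\lambda_0$ as $T\to\infty$.

For large $T$, we have thus written $I$ as a convex combination of elements of $\mathcal K$. The element with $j=2$ is interior by the box principle. This proves the claim.

\emph{Step 3: equal sizes.} Take the $n$th power of the partition of Step~2. Its $2^n$ parts are good, and they have at most $n+1$ different sizes. Distribute the parts of each size evenly among $p$ sets $\Omega_1,\dots,\Omega_p$, and put the at most $p-1$ left over in a set $\Omega_*$. The density $\mu$ of $\Omega_*$ tends to $0$ as $n\to\infty$.

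Fix a space $Z$ with $|Z|\ge|U|$, split into $p$ sets $Z_c$ of equal size. The sets $(\Omega_c\times Z)\cup(\Omega_*\times Z_c)$ form a partition into equal parts, and each contains lines in all directions. Using the standard basis on $Z_c$, each realises $R_\lambda\otimes R_{(1-\mu)\lambda'+\mu}$ for all $\lambda$ near $0$ and all $\lambda'$ in a fixed neighbourhood of $0$. For small $\mu$ they are good, by the box principle.
\end{proof}

\section{Gluing}\label{sec:glue}

We keep the notation of Section~\ref{sec:good} and put $Q=U/N$. A \emph{lower basis} on a set $X$ is a list of $|X|$ vectors of $U^X$ that are pairwise orthogonal at all lower characters. Matrices over $Q$ are lifted to $U$ arbitrarily. We first record what Theorem~\ref{thm:glue} gives for a group for which it is known.

\begin{lemma}\label{lem:cons}
Suppose that Theorem~\ref{thm:glue} holds for an abelian group. Then so does Theorem~\ref{thm:ab}. Moreover, if $K$ and $n$ are smooth and $e$ is large, a single matrix over this group solves $T_{K,m^e/n}$ at all non-trivial characters.
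\end{lemma}

\begin{proof}
For each kernel, choose an element $g$ such that $\chi(g)$ has prime order $\ell$. Send the residues $a=0,\dots,\ell-1$ to $ag$, so that $\chi$ induces a non-trivial character of $\Z_\ell$. Proposition~\ref{prop:prime} gives difference matrices of size $nm^e$ over each $\Z_\ell$. Together with Lemma~\ref{lem:template}, it also gives solutions of $T_{K,m^e/n}$ over each $\Z_\ell$. In both cases, take a common refinement.
\end{proof}

In the next two subsections we assume that Theorem~\ref{thm:glue} holds for $Q$. We fix a power $k>1$ of $m$ in $\Ord(N)\cap\Ord(Q)$. Let $\beta_1,\dots,\beta_k$ and $\gamma_1,\dots,\gamma_k$ be the rows of difference matrices over $N$ and over $Q$ respectively, with $\gamma_1=0$.

\subsection{A family with two resolutions}

\begin{proposition}\label{prop:family}
There is a set $X$, whose size is a power of $m$, with the following property. For every large power $t$ of $k$, there are vectors $(z_i)_{i\in\mathcal I}$ in $U^{X\times[k]}$ and surjections $\lambda^+:\mathcal I\to[kt]$ and $\lambda^-:\mathcal I\to[t]$ such that:
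\begin{enumerate}
\item[(a)] each fibre of $\lambda^-$ is a lower basis on $X\times[k]$;
\item[(b)] at an upper $\chi$, all fibres of $\lambda^+$ span the same subspace $W^\chi$, and each fibre restricts to an orthogonal basis of $\C^X$ on every slice $X\times\{c\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We drop the upper character from the notation for subspaces.

\emph{Step 1.} By taking products in Proposition~\ref{prop:good}, partition a space $\Gamma$ into $P\ge k^2$ good sets of equal size. By Lemma~\ref{lem:lines}, each of these sets $\Omega$ has $K_0$ bases $(z_{l,j})_{j\in\Z_{|\Omega|}}$, $l\in[K_0]$, whose uniform mixture realises $I$. We may use the same smooth $K_0$ for all $\Omega$. At each lower character, the $K=K_0|\Omega|$ convolution matrices $(\chi(z_{l,j}(x-a)))_{a,x}$ are then complementary. Their adjoints correspond to the vectors $z^*_{l,j}(x)=-z_{l,j}(-x)$. Translations and the map $z\mapsto z^*$ send bases of $\Omega$ to bases of $\Omega$.

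By Lemma~\ref{lem:cons}, let $\theta$ solve $T_{K,L}$ over $Q$, where $L\in\Ord(N)$ and $|\Gamma|L$ is a power of $m$. On $X_0=\Gamma\times[L]$, consider the vectors
$$(x,c)\longmapsto z^{\circ}_{l,j+h}(x-a)+\theta_{ic}+\beta(c).$$
Here $i\in[L]$, $a\in\Gamma$, $h\in\Z_{|\Omega|}$, and $\beta$ is a row of a fixed difference matrix of size $L$ over $N$. The symbol $T_{ic}$ determines the pair $(l,j)$, and whether $z^\circ$ means $z$ or $z^*$.

For fixed $(h,\beta)$, these vectors form a lower basis. For fixed $(i,a)$, they form an orthogonal basis of $V'_\Omega=V_\Omega\otimes\C^L$ at the upper characters. So this list $\mathcal Z_\Omega$ splits into $|X_0|/P$ lower bases, and also into $|X_0|$ bases of $V'_\Omega$.

\emph{Step 2.} We pass from $P$ subspaces to $k$ subspaces. Write $P=ka+b$ with $0\le b<k$. Divide the sets $\Omega$ into classes $\mathcal J_1,\dots,\mathcal J_k$ of size $a$ and a class $\mathcal J_0$ of size $b$. On $X=X_0\times[k]$, the spaces
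$$W_j=\bigoplus_{\Omega\in\mathcal J_j}V'_\Omega\otimes\C^k\ \oplus\ \bigoplus_{\Omega\in\mathcal J_0}V'_\Omega\otimes\chi(\beta_j),\qquad j\in[k],$$
form an orthogonal decomposition of $\C^X$.

Fix $j$. Choose a map $\varphi:\mathcal J_j\times[k^2]\to[k]$ that takes the value $1$ exactly $P-bk$ times, and every other value $P$ times. For $1\le l\le|X_0|$ and $n\in[k^2]$, the following vectors form a basis of $W_j$:
$$z\oplus(\gamma_{\varphi(\Omega,n)}+\beta_w)\quad(\Omega\in\mathcal J_j,\ w\in[k]),\qquad z\oplus\beta_j\quad(\Omega\in\mathcal J_0),$$
where $z$ runs through the $l$th basis of $V'_\Omega$.

Consider the union of these $k|X|$ bases modulo $N$. Each $\gamma_i$ is accompanied by exactly $kP$ complete lists $\mathcal Z_\Omega$, that is, by $|X|$ lower bases on $X_0$. Choosing one lower basis for each $i$ gives a lower basis on $X$. So the union splits into $|X|$ lower bases.

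\emph{Step 3.} Replace each vector $z$ constructed for $W_j$ by $z\oplus\gamma_j$. The $l$th fibre of $\lambda^+$ is the union over $j$ of the $l$th bases of $W_j$. The $l$th fibre of $\lambda^-$ is the union over $j$ of the $l$th lower bases. Then (a) and (b) hold with $t=|X|$ and $W=\bigoplus_jW_j\otimes\chi(\gamma_j)$. Repeating the family gives every multiple of $|X|$.
\end{proof}

\subsection{Gluing the upper and the lower characters}

\begin{proposition}\label{prop:two}
Let $\theta^+,\theta^-\in U^{L\times L}$. For every large power $y$ of $m$, some matrix of size $Ly$ refines $\theta^+$ at all upper characters and $\theta^-$ at all lower characters.
\end{proposition}

\begin{proof}
Take $t=k^d$ large and divisible by $|U|^L$, and apply Proposition~\ref{prop:family}. Let $\beta'_\nu$ ($\nu\in[kt]$) and $\gamma'_\mu$ ($\mu\in[t]$) be the rows of difference matrices over $N$ and $Q$. We use both the rows and the columns of the array $z_i(x,c)$, and put
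\begin{align*}
a(w,i)&:\ (x,c)\longmapsto z_i(x,c)+\beta_w(c),\\
a'(\mu,\nu,c,x)&:\ i\longmapsto z_i(x,c)+\gamma'_\mu(\lambda^-(i))+\beta'_\nu(\lambda^+(i)).
\end{align*}
Two vectors of the same kind are orthogonal in the following cases.
\begin{enumerate}
\item[(U1)] Vectors $a$, at upper characters: $w$ differs; or $w$ and $\lambda^+(i)$ agree and $i$ differs.
\item[(U2)] Vectors $a'$, at upper characters: $\mu$ agrees and $\nu$ differs; or $\mu,\nu,c$ agree and $x$ differs.
\item[(L1)] Vectors $a$, at lower characters: $\lambda^-(i)$ agrees and $i$ differs.
\item[(L2)] Vectors $a'$, at lower characters: $(\mu,c,x)$ differs.
\end{enumerate}
Indeed, by (b) two vectors of $W^\chi$ have the same inner product on every slice, which gives (U1). Next, the sum of $\chi(z_i(x,c)-z_i(x',c'))$ over a fibre of $\lambda^+$ is $k|X|$ times an entry of the projection onto $W^\chi$. So it does not depend on the fibre. It vanishes if $c=c'$ and $x\ne x'$. This gives (U2). Properties (L1) and (L2) follow from (a) in the same way.

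Identify $[t]$ with $[k]^d$. Let $w=(w_1,\dots,w_d)\in[t]$, $\mu_0\in[t]$, $\mathbf i\in\mathcal I^d$ and $\mathbf x\in X^d$. Put $\mu_j=\lambda^-(i_j)$, write $\mu_d=(c_1,\dots,c_d)$, and define
$$b(w,\mu_0;\mathbf i,\mathbf x)=\bigoplus_{j=1}^d\Big(a(w_j,i_j)\oplus a'\big(\mu_{j-1},\lambda^+(i_j),c_j,x_j\big)\Big).$$
These vectors have length $y=(k|X||\mathcal I|)^d$, a power of $m$. There are exactly $y/t$ of them for each pair $(w,\mu_0)$.

Vectors with different $w$ are orthogonal at the upper characters, by (U1). Vectors with different $\mu_0$ are orthogonal at the lower characters, by (L2). We claim that two vectors with the same $(w,\mu_0)$ and different $(\mathbf i,\mathbf x)$ are orthogonal at all non-trivial characters.
\begin{itemize}
\item At an upper character, take the first $j$ for which $i_j$ differs. Then $\mu_{j-1}$ agrees. Apply (U2) if $\lambda^+(i_j)$ differs, and (U1) otherwise. If $\mathbf i$ agrees, some $x_j$ differs and (U2) applies.
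\item At a lower character, (L2) applies unless all $\mu_j$ and all $x_j$ agree. In that case some $i_j$ differs and (L1) applies.
\end{itemize}

Now identify $[t]$ with the group $U^L\times\Z_{t/|U|^L}$, and let $\bar g\in U^L$ denote the projection of $g$. For $l\in[L]$, let $\theta_l^\pm\in U^L$ be the rows of $\theta^\pm$. The required matrix has the $Ly$ rows
$$\bar g\oplus b(g-\theta^+_l,\ g-\theta_l^-;\ \mathbf i,\mathbf x).$$
Take two distinct rows, with indices $(l,g)$ and $(l',g')$, and an upper $\chi$. Their $b$-components are orthogonal, unless $l\ne l'$ and $g-\theta_l^+=g'-\theta^+_{l'}$. In that case the corresponding block of the Gram matrix is a multiple of $\sum_c\chi(\theta^+_{lc}-\theta^+_{l'c})T_{lc}T_{l'c}^*$. The diagonal blocks are $y\sum_cT_{lc}T_{lc}^*$. So the matrix refines $\theta^+$ at $\chi$. The lower characters are treated in the same way.

So far $y$ is one particular power of $m$, depending only on $t$. Apply the construction with a common $t$ to difference matrices over $N$ and $Q$, of size $m^e$ and of size $m^{e+1}$. We obtain two consecutive powers of $m$ in $\Ord(U)$, hence all large powers. Refining further by these difference matrices gives every large $y$.
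\end{proof}

\subsection{Proof of Theorems~\ref{thm:glue} and~\ref{thm:ab}}

We prove Theorem~\ref{thm:glue} for every set $S$ of non-trivial characters, by induction on $|U|$ and then on $|S|$.

If all $\chi\in S$ have the same kernel, take $\theta^\chi\oplus H$. Here $H$ is given by Proposition~\ref{prop:prime} and is sent into $U$ as in the proof of Lemma~\ref{lem:cons}. If the kernels have a non-trivial intersection, pass to the quotient by it.

In the remaining case, some $\chi\in S$ has a non-trivial kernel. Choose a subgroup $N$ of prime order in it. Then $S$ contains both upper and lower characters. By induction there are matrices $\theta^+$ and $\theta^-$ of the same size that deal with these two parts of $S$. The theorem holds for $U/N$, so Proposition~\ref{prop:two} gives a common refinement.

Theorem~\ref{thm:ab} now follows from Lemma~\ref{lem:cons}. \qed

\section{Arbitrary finite groups}\label{sec:general}

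Let $G$ have order $s\ge2$. We identify its elements with the unitary matrices by which they act on the functions of mean zero on $G$. A sum of elements of $G$ is then zero exactly when all elements occur equally often. Thus \emph{a square matrix over $G$ is a difference matrix if and only if it is scaled unitary}.

For a function $f$ from an abelian group to $G$, put $\hat f(\chi)=\sum_xf(x)\chi(x)$. The function $f^*(x)=f(-x)^{-1}$ has the coefficients $\hat f(\chi)^*$. Translating $f$ multiplies its coefficients by phases, and these phases can be glued. However, templates need commuting matrices. We therefore use functions each of whose coefficients involves only one element of $G\setminus\{1\}$.

\subsection{Tame functions}

Let $\Gamma$ be a finite abelian group. A \emph{colouring} assigns to each non-trivial character $\xi$ of $\Gamma$ an element $\col(\xi)\in G\setminus\{1\}$, depending only on $\ker\xi$. A function $\phi:\Gamma\to G$ is \emph{tame} for this colouring if it is given with real numbers $\sigma$, $\alpha(\xi)$, $\delta(\xi)$ such that
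$$\sum_x\phi(x)=\sigma,\qquad\hat\phi(\xi)=\alpha(\xi)\col(\xi)+\delta(\xi)\quad(\xi\ne1).$$
Its \emph{cross term} is $\kappa=|\Gamma|^{-1}\sum_{\xi\ne1}\alpha(\xi)\delta(\xi)$. A \emph{balanced list} is a finite list of functions, tame for one colouring, whose sums $\sigma$ add up to zero.

\begin{lemma}\label{lem:tame}
There is an abelian group $\Gamma$ with the following property. For every rational $\tau\in[|\Gamma|/2,|\Gamma|]$, there is a random balanced list, with finitely many outcomes and rational probabilities, such that a uniform member of the list satisfies $\E\sigma^2=\tau$ and $\E\kappa=0$.
\end{lemma}

\begin{proof}
Let $q\equiv-1\pmod s$ be a large prime power. Colour the $q+1$ lines through the origin of $\F_q^2$ by $G\setminus\{1\}$, as evenly as possible. A non-trivial character is trivial on exactly one line, and it receives the colour of that line.

Let $\nu$ be a multiple of $s$ with $0\le\nu\le q+1+s$, and select $\nu/s$ lines of each colour. Let $\phi^q_\nu$ be equal to the colour on the non-zero points of the selected lines, and to $1$ elsewhere. Since $\sum_{g\ne1}(g-1)=-s$, its coefficient at $\xi$ is $q(\col(\xi)-1)+\nu$ if the line of $\xi$ is selected, and $\nu$ otherwise. So it is tame, with
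\begin{equation}\label{eq:spread}
\sigma=q^2-(q-1)\nu,\qquad\kappa=\frac{(s-1)(q-1)}{sq}\,\nu(\nu-q).
\end{equation}

Fix a prime $p\equiv-1\pmod s$. Let $q_0=p^2$, let $q_1$ be a large odd power of $p$, and put $q=q_0q_1$ and $\Gamma=\F_q^2\cong\F_{q_0}^2\times\F_{q_1}^2$. The estimates below are for $q_1\to\infty$. Two tame functions with the same colouring and integer sums $\sigma^+>0>\sigma^-$ form a balanced list when suitably repeated. For this list $\E\sigma^2=\sigma^+|\sigma^-|$. By~\eqref{eq:spread}:
\begin{enumerate}
\item the pair $\phi^q_{q+1},\phi^q_{q+1+s}$ gives $\E\sigma^2\asymp q$ and $\E\kappa\asymp q$;
\item the pair $\phi^q_0,\phi^q_{q+1+s}$ gives $\E\sigma^2\asymp q^3$ and $\E\kappa\asymp q$.
\end{enumerate}

We need a third pair, with a negative cross term. Choose distinct lines $L_g$ ($g\ne1$), $L'$ and $L''$ through the origin of $\F_{q_0}^2$. Choose multiples $\nu',\nu''$ of $s$, both equal to $q_1/2+O(1)$, with sum $q_1+1$. Define $\psi^+$ by its slices $\psi^+(x,\cdot)$. For $x\ne0$, the slice is the constant $g$ if $x\in L_g$, it is $\phi^{q_1}_{\nu'}$ if $x\in L'$, and it is $\phi^{q_1}_{\nu''}$ if $x\in L''$. All other slices are $\phi^{q_1}_{q_1+1}$. Define $\psi^-$ in the same way, but with $\phi^{q_1}_{q_1+1+s}$ at $x=0$. Their sums are
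$$\sigma^+=q_0^2-s(q_0-1)>0,\qquad\sigma^-=\sigma^+-s(q_1-1)<0 .$$

A character that is non-trivial on $\F_{q_1}^2$ receives the colour of its restriction. The coefficients there have the tame form, and $\alpha,\delta$ are real because the slices at $x$ and $-x$ agree. By Parseval's identity, these characters contribute to $\kappa$ the sum of the cross terms of the non-constant slices. By~\eqref{eq:spread} this is $\asymp-q^2$.

The other characters see only the sum of each slice. As a function of $x$, this sum is
$$q_1^2\Big(\sum_{g\ne1}g\,\mathbf 1_{L_g}+\tfrac12\mathbf 1_{L'}+\tfrac12\mathbf 1_{L''}\Big)+O(q),$$
where the error is real and even. So the coefficient is $q_1^2q_0\,g+O(q)$ at the non-trivial characters that are trivial on $L_g$, and it is real at the others. These characters contribute $O(q)$ to $\kappa$. The third pair is thus tame, with $\E\sigma^2\asymp q$ and $\E\kappa\asymp-q^2$.

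Mixing the third list with the first so that $\E\kappa=0$ gives $\E\sigma^2\asymp q$. Mixing it with the second gives $\E\sigma^2\asymp q^3$. A mixture of these two reaches $\tau$.
\end{proof}

\subsection{Bricks}

Let $u=|U|$, and let $E\subset\C^U$ be the space of functions of mean zero. From now on, spaces of functions are tacitly tensored with the space on which $G$ acts. A \emph{brick} of parameter $y$ is a matrix with rows and columns indexed by $\Z_u\times[y]\times U$, such that:
\begin{itemize}
\item an entry is $0$ if the two $\Z_u$-coordinates agree, and it belongs to $G$ otherwise;
\item the matrix is scaled unitary on $\C^{\Z_u\times[y]}\otimes E$, and it vanishes on the orthogonal complement.
\end{itemize}
Counting the non-zero entries shows that the square of the scale is $u^2y$.

\begin{proposition}\label{prop:brick}
There is an abelian group $U$ of even order $u$ such that a brick exists for every large power $y$ of $u$.
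\end{proposition}

\begin{proof}
\emph{Step 1: random functions.} Take $\Gamma$ from Lemma~\ref{lem:tame} and put $n=|\Gamma|$. Fix random lists for the two values $\tau=n$ and $\tau=n^2/(n+1)$. By repetition, all lists have the same length $k$. By Theorem~\ref{thm:ab}, choose $u'\in\Ord(\Z_k)$ divisible by $n$, $k!$, $s!$, $|\mathrm{Aut}\,\Gamma|$ and the denominators of the probabilities. Put $U=\Gamma\times\Z_{u'}$, and use the admissible integer $m=u=nu'$.

Take a difference matrix over $\Z_k$ with columns indexed by $\Z_{u'}$ and with one zero row. Assign a non-zero row to each $c\in\Z_u\setminus\{0\}$, so that each such row is used $w$ times for some $w\in\{n,n+1\}$. This is possible because $u-1=n(u'-1)+(n-1)$.

Let $\beta$ be the row assigned to $c$, and $w$ its multiplicity. Draw a list with $\tau=n^2/w$, and number its members $\phi_a$, $a\in\Z_k$, in uniformly random order. Put
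$$f_c(x,x')=\pi\big(\phi_{\beta(x')}(Ax+t_{x'})\big).$$
Here $\pi$ is a uniform permutation of $G$ fixing $1$, $A$ is a uniform automorphism of $\Gamma$, and the $t_{x'}\in\Gamma$ are uniform. All choices are independent, also for different $c$. Note that $\pi$ acts linearly on combinations of elements of $G$, since their only linear relation is $\sum_gg=0$. The row $\beta$ takes all values equally often, so $f_c$ has sum zero.

Let $\chi=(\xi,\xi')\ne1$. If $\xi\neq1$, then $\hat f_c(\chi)$ is a linear combination of $1$ and $g=\pi(\col(\xi\circ A^{-1}))$. If $\xi=1$, it is a scalar, and we put $g=\pi(g_0)$ for a fixed $g_0\ne1$. Let $h>1$ be a power of $u$ in $\Ord(U)$. Attach to $f_c$ an independent uniform element $j$ of $[h/(s-1)]$. We call $(g,j)$ the \emph{label} of $f_c$ at $\chi$. There are $h$ labels, and the label depends on $\chi$ only through its kernel.

Let $X_{c,\ell}$ be $\hat f_c(\chi)$ if the label is $\ell$, and $0$ otherwise. We claim that
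\begin{equation}\label{eq:iso}
\E X_{c,\ell}=0,\qquad\sum_{c\ne0}\E\,X_{c,\ell}X_{c,\ell}^*=\frac{u^2}h .
\end{equation}
The first identity comes from the translations if $\xi\ne1$, and from the random order if $\xi=1$. For the second, note that the label is uniform and independent of the list, its order, $A$ and the translations.

Suppose $\xi\ne1$. The translations remove the products of different slices. The group $\Gamma$ is elementary abelian, so $\xi\circ A^{-1}$ is a uniform non-trivial character. The terms in $g+g^{-1}$ thus vanish, because $\E\kappa=0$. By Parseval's identity, what remains is
$$\frac1h\sum_{c\ne0}u'\,\frac{n^2-\tau_c}{n-1}=\frac{u'}h\cdot\frac{(u-1)n^2-(u'-1)n^2}{n-1}=\frac{u^2}h .$$

Suppose $\xi=1$. Each non-zero row carries a total variance $w\tau=n^2$. The sums of two different members of a list have correlation $-1/(k-1)$. Two distinct columns agree in $u'/k-1$ non-zero rows, and differ in $u'-u'/k$ rows. So the covariance matrices of the slice sums add up to $n^2(u'I-J)$. At $\xi'\ne1$ this gives $n^2u'^2=u^2$, which proves~\eqref{eq:iso}.

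\emph{Step 2: gluing.} All probabilities have smooth denominators. We may therefore list the outcomes as $(f_{v,c})_{c\ne0}$, with $v$ uniform in $[K]$ and $K$ smooth. By Lemma~\ref{lem:cons}, let $\theta$ solve $T_{K,L}$ over $U$, where $L$ is a power of $u$.

Form an array of functions with rows $(i,c,a)$ and columns $(i',c',a')$ in $[L]\times\Z_u\times[h]$. The entry is $0$ if $c=c'$. Otherwise it is $f_{v,c'-c}$ if $T_{ii'}=A_v$, and $f^*_{v,c-c'}$ if $T_{ii'}=A_v^*$.

Fix $\chi\ne1$, and let $\Pi$ be the cyclic shift on $\Z_u$. For a label $\ell=(g,j)$, the $K$ outcomes of $\sum_c\Pi^c\otimes X_{c,\ell}$ are polynomials in the commuting unitary matrices $\Pi\otimes I$ and $I\otimes g$. By~\eqref{eq:iso} they are complementary. Substituting them in the template gives a scaled unitary matrix $M_\ell$, whose scale does not depend on $\ell$.

Let $\rho_\ell$ be the rows of a difference matrix of size $h$ over $U$. Give the phase $\theta_{ii'}+\rho_\ell(a)-\rho_\ell(a')$ to each entry coming from a function of label $\ell$, and the phase $0$ to the zero entries. With these phases, the array of coefficients at $\chi$ is
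$$\sum_\ell M_\ell\otimes\chi(\rho_\ell)\chi(\rho_\ell)^* .$$
It is scaled unitary, because the vectors $\chi(\rho_\ell)$ form an orthogonal basis.

These phases depend only on $\ker\chi$. By Theorem~\ref{thm:glue}, after repeating the rows and columns, one matrix of phases works for all $\chi\ne1$. Translate each function by its phase, and replace the resulting function $f$ by the block $(f(x'-x))_{x,x'\in U}$. The matrix obtained is scaled unitary at each $\chi\ne1$, with a scale independent of $\chi$ by~\eqref{eq:iso}. It vanishes at $\chi=1$. So it is a brick.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We use the following theorem of Barber, K\"uhn, Lo and Osthus~\cite{BKLO}, which we only need for regular $F$. \emph{For every regular graph $F$ there is $\epsilon>0$ such that every graph with $b$ vertices, $b$ large, and minimum degree at least $(1-\epsilon)b$ is an edge-disjoint union of copies of $F$, provided its degrees are multiples of the degree of $F$ and its number of edges is a multiple of that of $F$.}

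Take $U$ from Proposition~\ref{prop:brick}. Choose $e$ such that $u^j\in\Ord(U)$ for all $j\ge e$, and such that there is a brick with $y=z^2$, where $z=u^e$. Let $b=u^d$ be large. We construct a matrix over $G$ with rows and columns indexed by $[b]\times U^d$. The sets $\{i\}\times U^d$ are called \emph{blocks}.

Fill the diagonal squares with the identity of $G$. This part multiplies by $b$ the functions that are constant on each block. It vanishes on the space $\mathcal E$ of functions of mean zero on each block. We shall fill all other positions with copies of the brick, which together act on $\mathcal E$ as $b$ times a unitary map and vanish on its complement.

\emph{Bundles and sockets.} A \emph{$w$-bundle} on a set of indices is a map from this set onto $[w]\times U$ with fibres of equal size. Its \emph{space} is the pull-back of $\C^w\otimes E$, extended by zero. This space has dimension $(u-1)w$. We use three facts.
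\begin{itemize}
\item On a block, the functions of mean zero are the orthogonal sum of the spaces of the $u^j$-bundles $x\mapsto((x_1,\dots,x_j),x_{j+1})$, for $0\le j<d$.
\item If $h\in\Ord(U)$, a $wh$-bundle splits orthogonally into $h$ $w$-bundles. Indeed, compose it with $(i,a,x)\mapsto(i,x+\rho(a))$, where $\rho$ runs through the rows of a difference matrix.
\item Given $w$-bundles on $a$ disjoint sets of equal size, their union is an $aw$-bundle.
\end{itemize}
A \emph{socket of width $a$} consists of $y$-bundles on disjoint sets $X_c$, $c\in\Z_u$, each of which is a union of $a$ blocks. It thus maps onto the index set of the brick, with fibres of size $ab/(uy)$.

Take two sockets of widths $a$ and $a'$ with $aa'=y$. Pull the brick back through the first on the rows, and through the second on the columns. This fills the positions in $X_c\times X'_{c'}$, for $c\ne c'$, with elements of $G$. The resulting operator maps the space of the second socket onto that of the first, and it vanishes on the orthogonal complement. It multiplies squared norms by
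$$u^2y\cdot\frac{ab}{uy}\cdot\frac{a'b}{uy}=b^2 .$$
It remains to decompose $\mathcal E$ into sockets, and to pair them so that each position outside the diagonal squares is filled once. A pair is used in both orders, and a socket may be paired with itself. The filled squares can then be seen as edges of the complete graph on the blocks. A $w$-bundle on a block accounts for $(u-1)w$ edges at that block, which is exactly its dimension.

\emph{Small bundles.} Divide the blocks into districts $\mathcal D_t$, $t\in\Z_n$, of $uyz$ blocks each. For each $t$ and each $0\le j<2e$, put $w=y/u^j$ and proceed as follows.

Join the $u^j$-bundles of the blocks of $\mathcal D_t$ into $zu^j$ sockets of width $w$. In each of the first $u^{j+1}$ blocks of $\mathcal D_{t+j+1}$, take a fresh $yz$-bundle from a splitting of the $u^{d-1}$-bundle, and split it into $zu^j$ $w$-bundles. Join these into $zu^j$ sockets of width $u^j$. Pair the two sets of sockets.

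For $n>4e$, no edge is used twice. The number of edges used at each block is bounded independently of $d$.

\emph{The remaining bundles.} All unused bundles have sizes $u^j$ with $j\ge2e$, so they split into $z$-bundles. The functions of mean zero on a block form a space of dimension $b-1$. Hence, in the graph of unused edges, the degree of a block is $(u-1)z$ times its number of $z$-bundles. This degree is $b-O(1)$. All districts have the same degree sum, so the number of edges is an integer multiple of $(u-1)zn/2$. For large $d$, we have $uz\mid n$.

Let $F$ be the complete $u$-partite graph with parts of size $z$. It has degree $(u-1)z$ and $u(u-1)z^2/2$ edges. By the theorem quoted above, the unused edges decompose into copies of $F$. Each block lies in as many copies as it has $z$-bundles, so we can give one bundle to each copy. Every copy of $F$ then carries a socket of width $z$, which we pair with itself.

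All positions are now filled once, and the spaces of the sockets form an orthogonal decomposition of $\mathcal E$. The matrix is $b$ times a unitary matrix. It is therefore a difference matrix of size $b^2=u^{2d}$ over $G$. \qed

\section{Extensions and open questions}

\subsection{Block structure}

The matrices of Theorem~\ref{thm:main} are analogues of Bush-type Hadamard matrices. Their diagonal squares are constant. In every other square, each row and each column contains all elements of $G$ equally often. By the correspondence in~\cite{Ju}, every finite group also acts regularly on the classes of some symmetric transversal design. In particular, such designs exist with every class size.

\subsection{Which sizes occur?}

The sizes given by our proofs are enormous, and we have not tried to estimate them.

\begin{open}
What is the least size $k>1$ of a difference matrix over $\Z_6$, over $S_3$, or over $A_5$?
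\end{open}

\begin{open}
Does Theorem~\ref{thm:ab} hold for every finite group? Does every group of odd order have a difference matrix of odd size $k>1$?
\end{open}

\end{document}
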